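# Talagrand's Inequality from Spectral Independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Talagrand's convex distance inequality for every distribution on $k$-element sets whose links have second eigenvalue $O(1/k)$. No assumption is made on degrees or marginals. In particular, Hamming-Lipschitz functions have Gaussian tails on every high-dimensional expander below the trickling-down threshold, including bounded-degree ones, where log-Sobolev methods fail. The previous bound was exponential. As a consequence, a random 99% of a sample from any spectrally independent distribution satisfies Talagrand's inequality, and we show that this is false for the whole sample. We also obtain Chernoff-type bounds for nonlinear functions, and optimal inclusion sampling from spectral independence.

## 1 Introduction

**Concentration of dependent random variables.** For independent random variables, Chernoff bounds control sums in terms of their mean, and McDiarmid's inequality controls Lipschitz functions in terms of the number of variables. Talagrand's convex distance inequality [T95] implies both up to constants. It also covers suprema, eigenvalues and the values of many optimization problems.

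Parts of this theory survive under dependence. McDiarmid's inequality holds under stochastic covering [PP14] and strong log-concavity [CGM19]. Talagrand's inequality holds under Dobrushin's condition [P14] and for Bernoulli variables conditioned on their sum [AP21]. Kaufman, Kyng and Soldà [KKS22] proved scalar and matrix Chernoff bounds when the influence matrix has bounded $\ell_\infty$ norm. They proposed this as a first step toward a theory of concentration for the spectral conditions used to study mixing times.

**Concentration from spectral assumptions.** Spectral conditions give Poincaré inequalities, and hence exponential tails. Gaussian tails for nonlinear functions are usually obtained in one of two ways. One couples the distributions obtained by conditioning on different elements, or one proves that a random walk contracts entropy.

Both methods fail on bounded-degree high-dimensional expanders. There, conditioning on one element confines the whole sample to a bounded neighborhood. A point mass has relative entropy of order $\log n$, and a step of the walk removes only a bounded amount of it.

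The closest earlier work is by Dikstein and Hopkins [DH24]. Below the trickling-down threshold, they proved the tail bound $\exp(-\Omega(t/\sqrt k))$ for Lipschitz functions. They obtained Gaussian tails for sums and for averages over subsets, either on $\sqrt k$ of the $k$ elements or assuming eigenvalues as small as $2^{-k}$. Recent work still relies on or quotes these bounds [BNZ26, BH26].

**Our contributions.** A distribution $\mu$ is *$k$-homogeneous* if it is supported on $k$-element subsets of $[n]$. For $c\in\mathbb R^n$, write $c(S)=\sum_{v\in S}c(v)$.

If $\Pr_\mu[T\subseteq S]>0$, the *link* $\mu^T$ is the law of $R=S\setminus T$ given $T\subseteq S$. When $m=k-|T|\ge2$, its *local walk* is the Markov chain on elements of positive marginal that moves from $u$ to $v\ne u$ with probability $\Pr[v\in R\mid u\in R]/(m-1)$.

**Definition 1.1.** For $\gamma\ge0$, we call $\mu$ a *$\gamma$-local spectral expander* if the local walk of every link has second largest eigenvalue at most $\gamma$. For $\eta\ge1$, we call $\mu$ *$\eta$-spectrally independent* if every link and every $c\in\mathbb R^n$ satisfy
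$$\operatorname{Var}_{\mu^T}[c(R)]\le\eta\sum_v\Pr_{\mu^T}[v\in R]\,c(v)^2 .$$

The second condition is the one-sided form of the spectral independence of [ALG20]. It bounds the largest eigenvalue of the influence matrix whose $\ell_\infty$ norm is bounded in [KKS22].

A *weight* is a vector $\alpha\in\mathbb R^n_{\ge0}$ with $\|\alpha\|_2\le1$. The *convex distance* from $S$ to a nonempty family $A$ is
$$d(S,A)=\max_{\alpha\text{ a weight}}\ \min_{S'\in A}\ \alpha(S\setminus S').$$
When a point of a product space is encoded by its set of (coordinate, value) pairs, this is exactly Talagrand's distance. It is also the form used for point processes [R13].

We call $f$ *admissible* if there are weights $\alpha_S$ such that
$$f(S)-f(S')\le\alpha_S(S\setminus S')\qquad\text{for all }S,S'\in\operatorname{supp}\mu .$$

Our main theorem is the following.

**Theorem 1.2.** *For every $D\ge1$ there is a constant $C_D=(2D)^{O(D)}$ with the following property. Let $\mu$ be a $k$-homogeneous $(D/k)$-local spectral expander, and let $S\sim\mu$. For every nonempty family $A\subseteq\operatorname{supp}\mu$, every admissible $f$ and every $t\ge0$,*
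$$\mu(A)\cdot\Pr[d(S,A)\ge t]\le e^{-t^2/C_D}\qquad\text{and}\qquad\Pr\big[|f(S)-\mathbb Ef|\ge t\big]\le6e^{-t^2/C_D}.$$

Let $\mu_\ell$ denote the law of a uniformly random $\ell$-element subset of $S\sim\mu$.

**Corollary 1.3.** *If $\mu$ is $k$-homogeneous and $\eta$-spectrally independent and $1\le\ell<k$, then Theorem 1.2 applies to $\mu_\ell$ with $D=\max\{1,\eta\ell/(k-\ell)\}$.*

The constant is therefore absolute for $\ell\le k/(2\eta)$, and depends only on $\eta$ for $\ell\le0.99k$. Some elements must be discarded, even for much weaker concentration.

**Proposition 1.4.** *For every $\varepsilon>0$ there is an $\eta$ such that, for arbitrarily large $k$, some $k$-homogeneous $\eta$-spectrally independent $\mu$ has families $A,B$ of measure at least $1/3$ with $|S\setminus S'|\ge k^{1-\varepsilon}$ for all $S\in A$, $S'\in B$.*

Kaufman, Kyng and Soldà asked whether every nonnegative Lipschitz function has fluctuations of order $\sqrt{\mathbb Ef}$, which would combine the Chernoff and McDiarmid bounds. This fails already for $k$ fair coins: the function $(\#\text{heads}-k/2)_+$ has both mean and typical fluctuation of order $\sqrt k$. Part (ii) below gives the combined bound under a self-bounding condition.

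**Corollary 1.5.** *Let $\mu$ be as in Theorem 1.2 and let $u\ge1$. Each of the following bounds holds with probability at least $1-e^{-u}$.*

*(i) If $|f(S)-f(S')|\le|S\setminus S'|$ for all $S,S'$, then $|f-\mathbb Ef|\le O(\sqrt{C_Dku})$.*

*(ii) If $f\ge0$ and $f(S)-f(S')\le a_S(S\setminus S')$ for nonnegative vectors $a_S$ with $\|a_S\|_2^2\le f(S)$, then*
$$|f-\mathbb Ef|\le O\big(\sqrt{C_D\,u\,\mathbb Ef}+C_Du\big).$$

Part (ii) applies to any maximum of linear functions with coefficients in $[0,1]$. An example is $\lambda_{\max}(\sum_{v\in S}Y_v)$ for matrices $0\preceq Y_v\preceq I$. Its fluctuations around its own mean thus obey a Chernoff bound with no dimension factor.

For averages over subsets, no elements need to be discarded.

**Corollary 1.6.** *Let $\mu$ be $k$-homogeneous and $\eta$-spectrally independent, let $1\le i\le k$, and let $\phi:\binom{[n]}i\to[0,1]$. If $U(S)$ is the average of $\phi$ over the $i$-element subsets of $S$, then*
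$$\Pr\big[|U-\mathbb EU|\ge\varepsilon\big]\le2\exp\left(-\Omega\left(\frac{\varepsilon^2k}{\eta i}\right)\right).$$

Dikstein and Hopkins proved the rate $\varepsilon^2k/i$ under their stronger hypotheses and showed that it is essentially optimal.

**Further related work.** Spectral independence gives entropy inequalities when the marginals are bounded below [CLV21, JPV26], or when it holds under all external fields [AJKPV22]. When entropy factorizes over single elements, as for strongly log-concave distributions [CGM19], the entropy method [BLM13] already gives inequalities like Theorem 1.2. Our theorem is aimed at distributions where this factorization fails. On the matrix side, the bounds of [KKS22] have been extended to Bernstein inequalities [AK25] and to strongly log-concave distributions [E26].

**Discussion and open questions.** We do not prove the matrix Chernoff bound under spectral independence. Corollary 1.5 controls the fluctuations of the largest eigenvalue, but not its mean. Our distance charges only for elements removed from $S$, so it covers increasing convex Lipschitz functions of the indicator vector, and we make no claim about non-monotone ones. We have not optimized $C_D$.

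**Organization of the paper.** Section 2 outlines the proof and Section 3 lists examples. Section 4 collects the tools and Section 5 proves the main theorem. The appendices prove two auxiliary lemmas, Corollary 1.6 and Proposition 1.4.

## 2 Overview of the proof

We use Marton's transportation method [M96]. Given a distribution $\nu$ with relative entropy $K$ with respect to $\mu$, we couple $S\sim\nu$ and $S'\sim\mu$ so that their weighted difference is $O(\sqrt{K+1})$.

We reveal the elements of $S$ at random times, as in the field dynamics [CFYZ21] and the negative-fields localization [CE22]. Meanwhile we maintain a completion $R$ of the revealed set, starting from $R=S'$. Its law is a link of $\mu$ under an external field, and we keep this law correct by swapping elements along an electrical flow. The Poincaré inequality bounds the cost of the swaps by a $\chi^2$-distance between the marginals $q$ of the unrevealed part of $S$ and the marginals $p$ of $R$.

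The difficulty is that entropy controls this distance only where $q/p$ is bounded. Revealing one element with $q\gg p$ could force all of $R$ to change. We therefore *slow down* the revelation of any element with $q>2p$ and *raise its field*. Once an element has accumulated a fixed delay, we *freeze* it and never reveal it.

Raising the field of such an element lowers the relative entropy at a rate comparable to the delay it causes. Hence only $O(K)$ elements of $S$ are frozen on average, and giving up on them costs weight $O(\sqrt K)$. The fields stay small enough to preserve the Poincaré inequality. The weight on the other unrevealed elements decays exponentially in time, so the swaps also cost $O(\sqrt K)$ in total.

## 3 Overview of distributions covered by the theorem

### 3.1 Complexes below the trickling-down threshold

Suppose that all local walks are irreducible, and that those with $|T|=k-2$ have second eigenvalue at most $\lambda/(k-1)$, where $0\le\lambda<1$. Oppenheim's theorem [O18] bounds the second eigenvalue of every local walk by $\lambda/((1-\lambda)(k-1))$. So Theorem 1.2 applies with $D=2/(1-\lambda)$.

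This includes the bounded-degree complexes of [LSV05, KO18] over large enough fields. At $\lambda=1$, even sums can fail to concentrate [DH24].

### 3.2 $\ell_\infty$-independent distributions

An $\ell_\infty$-independent distribution with parameter $\eta\ge1$ is $\eta$-spectrally independent. Corollaries 1.3 and 1.6 therefore apply to the homogeneous distributions surveyed in [KKS22]. These include spin systems, encoded as sets of (site, spin) pairs.

## 4 Preliminaries

Let $\pi$ be $m$-homogeneous, with marginals $p(v)=\Pr_\pi[v\in R]$ and local walk $P$. Write $\langle c,c'\rangle_p=\sum_vp(v)c(v)c'(v)$, and let $\|\cdot\|_p$ be the associated norm. If $\langle c,1\rangle_p=0$, expanding the square gives
$$\operatorname{Var}_\pi[c(R)]=\|c\|_p^2+(m-1)\langle c,Pc\rangle_p. \tag{1}$$
So under $\eta$-spectral independence, the nontrivial eigenvalues of $P$ lie in $\left[-\frac1{m-1},\frac{\eta-1}{m-1}\right]$.

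**Poincaré inequalities.** Define
$$\mathcal E_\pi(f)=\sum_{|U|=m-1}\Pr_\pi[U\subseteq R]\ \operatorname{Var}_\pi[f(R)\mid U\subseteq R].$$
This is $m$ times the Dirichlet form of the down-up walk. We say that $\pi$ has *Poincaré constant* $\Gamma$ if $\operatorname{Var}_\pi f\le\Gamma\mathcal E_\pi(f)$ for all $f$. For a linear function, each conditional variance is at most the second moment of the one free term. Hence
$$\operatorname{Var}_\pi[c(R)]\le\Gamma\|c\|_p^2. \tag{2}$$

**Theorem 4.1** (Alev and Lau [AL20]). *For $\gamma<1$, an $m$-homogeneous $\gamma$-local spectral expander has Poincaré constant $(1-\gamma)^{-(m-1)}$.*

**External fields and flows.** For $z\in\mathbb R^n_{>0}$, let $z*\pi$ be the distribution proportional to $\pi(R)\prod_{v\in R}z_v$. The next two lemmas are proved in Appendix A. The first uses Oppenheim's trickling-down argument in a continuous form, an idea from [AKV24].

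**Lemma 4.2.** *Let $\pi$ be an $m$-homogeneous $\gamma$-local spectral expander, and let $z\in[1,\rho]^n$ with $(\rho-1)m\gamma\le1/2$. Then $z*\pi$ is a $2\rho\gamma$-local spectral expander.*

A *flow* is a function $J(R,R')\ge0$ on ordered pairs in $\operatorname{supp}\pi$ with $|R\setminus R'|=1$. For $v\in R$, put
$$\operatorname{out}(R,v)=\sum_{R':\,R\setminus R'=\{v\}}\frac{J(R,R')}{\pi(R)},\qquad\operatorname{in}(R,v)=\sum_{R':\,R\setminus R'=\{v\}}\frac{J(R',R)}{\pi(R)}.$$

**Lemma 4.3.** *Let $\pi$ have Poincaré constant $\Gamma$ and let $c\in\mathbb R^n$. There is a flow, continuous in $(\pi,c)$ for fixed support, such that*
$$\sum_{R'}\big(J(R',R)-J(R,R')\big)=\pi(R)\big(c(R)-\langle c,1\rangle_p\big)\quad\text{for all }R, \tag{3}$$
$$\mathbb E_\pi\sum_{v\in R}\operatorname{out}(R,v)^2\le\Gamma^2\|c\|_p^2,\qquad\mathbb E_\pi\sum_{v\in R}\operatorname{in}(R,v)^2\le\Gamma^2\|c\|_p^2. \tag{4}$$

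**Entropy.** We write $\mathrm{KL}(\nu\|\pi)=\mathbb E_\nu\log(\nu/\pi)$. We use the standard inequality
$$\mathbb E_\nu f\le\mathrm{KL}(\nu\|\pi)+\log\mathbb E_\pi e^f. \tag{5}$$

## 5 Proof of the concentration bound

Throughout this section, $\mu$ is as in Theorem 1.2. The main step is the following coupling.

**Lemma 5.1.** *There is $L=(2D)^{O(D)}$ with the following property. If $K=\mathrm{KL}(\nu\|\mu)<\infty$, then there is a coupling of $S\sim\nu$ and $S'\sim\mu$ such that, for every family of weights $(\alpha_S)$,*
$$\mathbb E\,\alpha_S(S\setminus S')\le L\sqrt{K+1}\qquad\text{and}\qquad\mathbb E\,\alpha_{S'}(S'\setminus S)\le L\sqrt{K+1}.$$

A set of $j$ elements has weight at most $\sqrt j$. So if $k<8D$, any coupling works. Assume $k\ge8D$, and set
$$\gamma=\frac Dk,\qquad\theta=\frac1{5D},\qquad t_1=\log(12D),\qquad t_*=\log(4k),\qquad\Gamma=e^{6D}.$$
We first construct the coupling. We then prove Lemma 5.1 using a cost estimate, Lemma 5.4, whose proof comes afterwards.

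**The revealing process.** Draw $S\sim\nu$ and, independently, independent mean-one exponential clocks $(E_v)_{v\in[n]}$. The state at time $t\in[0,t_*]$ is $X_t=(t,T_t,\delta_t,h_t)$. Here $T_t\subseteq S$ is the revealed set, $\delta_t\in\mathbb R^n$ is a vector of delays, and $h_t\in\mathbb R^n$ is a field. Initially $T_0=\emptyset$ and $\delta_0=h_0=0$.

Put $m_t=k-|T_t|$. The state determines two distributions on $m_t$-element subsets of $[n]\setminus T_t$:
$$\nu_t(R)\propto\nu(T_t\cup R)\,e^{\delta_t(R)},\qquad\pi_t(R)\propto\mu(T_t\cup R)\,e^{h_t(R)}.$$
Let $q_t$ and $p_t$ be their respective marginals. If $p_t(v)=0$, then $q_t(v)=0$ and both remain zero. We stop updating such elements and omit them from all sums.

An element is *active* if $\delta_t(v)<\theta$, and *frozen* otherwise. Define the rates by the following table, where each entry is evaluated at $v$.

| | $w_t$ | $g_t$ | $\dot\delta_t$ | $\dot h_t$ |
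|---|---|---|---|---|
| $v$ active | $\min\{1,2p_t/q_t\}$ | $\min\{q_t/p_t,2\}$ | $1-w_t$ | $2(1-w_t)$ |
| $v$ frozen | $0$ | $0$ | $1$ | $\mathbf 1[t>t_1]$ |

In both rows, $p_tg_t=q_tw_t$ and $\dot\delta_t=1-w_t$. An element $v\in S$ is added to $T_t$ when $\int_0^tw_s(v)\,ds=t-\delta_t(v)$ reaches $E_v$.

There are at most $k$ revelations and $n$ freezings. Between these events and the time $t_1$, the state solves a differential equation with bounded, locally Lipschitz right-hand side. So the process is well defined.

Let $\mathcal F_t$ be the history of $X$. Given $S=T_t\cup R$, the likelihood of this history is $\prod_{v\in R}e^{-(t-\delta_t(v))}$ times a factor that does not depend on $R$. Hence the law of $S\setminus T_t$ given $\mathcal F_t$ is $\nu_t$. In particular, $X$ is a Markov process that reveals $v$ at rate $q_t(v)w_t(v)$.

Let $\sigma$ be the first time at which $m_t=0$ or $m_te^t\ge4k$. Then $\sigma\le t_*$.

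**Claim 5.2.** *For $t<\sigma$, the distribution $\pi_t$ has Poincaré constant $\Gamma$. So does $z*\mu^T$ for every link and every $z\in[1,e^{2\theta}]^n$.*

*Proof.* Each of these is an $m$-homogeneous link of $\mu$ under a field in some range $[1,\rho]^n$. We check that $(\rho-1)m\gamma\le1/2$, using $0\le h_t\le2\theta+(t-t_1)_+$.

For the second statement, and for $t\le t_1$, take $\rho=e^{2\theta}$. Then $(\rho-1)m\gamma\le(e^{0.4/D}-1)D\le e^{0.4}-1<1/2$.

For $t_1<t<\sigma$, take $\rho=e^{2\theta+t-t_1}$. Since $m_t\le4ke^{-t}$, we have $\rho m_t\gamma\le4e^{0.4}De^{-t_1}<1/2$.

The case $m\le1$ is trivial. For $m\ge2$ we have $2\rho\gamma\le1/m+2\gamma\le3/4$. Since $1-x\ge e^{-2x}$ on $[0,3/4]$, Lemma 4.2 and Theorem 4.1 give the Poincaré constant $e^{4\rho\gamma m}\le e^{2+4D}\le\Gamma$. ∎

**The companion process.** Put $c_t=\dot h_t+g_t-1$. If $v$ is active and $w_t(v)<1$, then $g_t(v)=2$. Therefore
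$$|g_t-1|\le|c_t|\le3|g_t-1|\ \text{ on active elements},\qquad c_t=-\mathbf 1[t\le t_1]\ \text{ on frozen elements}. \tag{6}$$
For $t<\sigma$, let $J_t$ be the flow given by Lemma 4.3 for $\pi_t$ and $c_t$.

We now define a Markov process $(X_t,R_t)_{t\le\sigma}$ without reference to $S$. Start from the same $X_0$ and from $R_0\sim\mu$. The vectors $\delta_t$ and $h_t$ evolve as before, and there are two kinds of jumps:

- *Revelation:* each $v\in R_t$ moves from $R_t$ to $T_t$ at rate $g_t(v)$.
- *Swap:* $R_t$ is replaced by $R'$ at rate $J_t(R_t,R')/\pi_t(R_t)$.

**Claim 5.3.** *The path $(X_t)_{t\le\sigma}$ has the same law as in the revealing process. The law of $R_t$ given $\mathcal F_t$ is $\pi_t$.*

*Proof.* We use induction on the number of revelations. Let $s$ be zero or a revelation time, and suppose that $R_s\sim\pi_s$ given $\mathcal F_s$. Until the next revelation, $X$ is deterministic.

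Let $y_t(R)$ be the conditional probability that there is no revelation in $(s,t]$ and $R_t=R$. It is the unique solution, with $y_s=\pi_s$, of
$$\dot y_t(R)=-g_t(R)y_t(R)+\sum_{R'}\left(\frac{y_t(R')}{\pi_t(R')}J_t(R',R)-\frac{y_t(R)}{\pi_t(R)}J_t(R,R')\right).$$
We have $\dot\pi_t(R)=\pi_t(R)\big(\dot h_t(R)-\langle\dot h_t,1\rangle_{p_t}\big)$. Together with (3) and the definition of $c_t$, this shows that the solution is
$$y_t=\exp\left(-\int_s^t\sum_vp_r(v)g_r(v)\,dr\right)\pi_t .$$
So $R_t\sim\pi_t$ as long as no revelation occurs, and $v$ is revealed at rate $p_t(v)g_t(v)=q_t(v)w_t(v)$. When this happens, the remaining set is distributed as the link of $\pi_{t-}$ at $v$, which is the new $\pi_t$. ∎

To obtain the coupling, run $(X_t,R_t)$ until time $\sigma$ and set $S'=R_0$. Then draw $S$ and the clocks from their conditional law given $(X_t)_{t\le\sigma}$, using fresh randomness. By Claim 5.3, the triple $(S,E,X)$ has its original law. Moreover, $S$ is the union of $T_\sigma$ and a sample from $\nu_\sigma$, so it depends on the past only through $X_\sigma$.

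**Lemma 5.4.** *In the revealing process, let $W=\mathbb E\int_0^{t_*}\|c_t\|_{p_t}^2\,dt$. Then*
$$W\le(2D)^{O(D)}K\qquad\text{and}\qquad\mathbb E\sqrt{m_\sigma}\le(2D)^{O(D)}\sqrt{K+1}.$$

*Proof of Lemma 5.1.* We treat the two inequalities separately.

*Elements of $S\setminus S'$.* Those outside $T_\sigma$ have total weight at most $\sqrt{m_\sigma}$. Each of the others entered $R_t$ by a swap and was later revealed.

Let $b_t(R,v)$ be the expectation of $\alpha_S(v)\mathbf 1[v\in T_\sigma]$ for the process started at $(X_t,R)$. Sum over all swaps, using the Markov property just after each one. By Claim 5.3, the expected weight of these elements is at most
$$\mathbb E\int_0^\sigma\sum_R\pi_t(R)\sum_{v\in R}\operatorname{in}_t(R,v)\,b_t(R,v)\,dt. \tag{7}$$

An element revealed after time $t$ has delay at most $\theta$, so its clock satisfies $E_v\ge t-\theta$. The clocks are independent of $S$. Jensen's inequality therefore gives
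$$\mathbb E\Big[\mathbf 1[t<\sigma]\sum_{v\in R_t}b_t(R_t,v)^2\Big]\le\mathbb E\sum_v\alpha_S(v)^2\,\mathbf 1[E_v\ge t-\theta]\le e^{\theta-t}.$$
By Cauchy–Schwarz and (4), the quantity (7) is at most $\Gamma\sqrt W\big(\int_0^\infty e^{\theta-t}dt\big)^{1/2}$. Hence
$$\mathbb E\,\alpha_S(S\setminus S')\le\mathbb E\sqrt{m_\sigma}+2\Gamma\sqrt W .$$

*Elements of $S'\setminus S$.* Follow each $v\in S'$ until it first leaves $R_t$, or until time $\sigma$. Call $v$ *exceptional* once it has spent total time $\theta$, during this period, being active with $|g_t(v)-1|>1/2$.

By Claim 5.3 and (6), the expected number of exceptional elements is at most $4W/\theta$. Their expected weight is thus at most $2\sqrt{W/\theta}$. The elements that stay until time $\sigma$ have weight at most $\sqrt{m_\sigma}$. Every other element of $S'\setminus S$ leaves by a swap before it becomes exceptional.

For $t<\sigma$, let $Q_t$ be the set of elements of $S'$ that have neither left nor become exceptional. Put $Q_t=\emptyset$ for $t\ge\sigma$. An active element gains delay only while $g=2$. So each $v\in Q_t$ has been active throughout $[0,t]$, and
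$$\int_0^tg_s(v)\,ds\ge\frac{t-\theta}2 .$$
Since $v$ leaves at rate at least $g_t(v)$, the process $\mathbf 1[v\text{ has not left}]\exp\big(\int_0^tg_s(v)\,ds\big)$, stopped at $\sigma$, is a supermartingale. It follows that $\Pr[v\in Q_t\mid S']\le e^{(\theta-t)/2}$.

By Cauchy–Schwarz and (4), the expected weight swapped out of $Q_t$ is
$$\mathbb E\int_0^\sigma\sum_{v\in Q_t}\alpha_{S'}(v)\operatorname{out}_t(R_t,v)\,dt\le\Gamma\sqrt W\left(\int_0^\infty e^{(\theta-t)/2}dt\right)^{1/2}\le2\Gamma\sqrt W .$$
Altogether,
$$\mathbb E\,\alpha_{S'}(S'\setminus S)\le\mathbb E\sqrt{m_\sigma}+2\sqrt{W/\theta}+2\Gamma\sqrt W .$$
Lemma 5.4 now gives both inequalities. ∎

*Proof of Lemma 5.4.* Let $K_t=\mathrm{KL}(\nu_t\|\pi_t)$, and let $N_t$ be the number of frozen elements of $S$. Define
$$G_t=\sum_{\text{active}}p_t(g_t-1)^2,\qquad B(t)=\mathbb E\int_0^t\sum_{\text{active}}(1-w_s)q_s\,ds .$$
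The quantity $B(t)$ is the expected total delay gained by elements of $S$ while active. Hence
$$\mathbb E\sum_{\text{frozen}}q_t=\mathbb EN_t\le B(t)/\theta. \tag{8}$$

*Step 1: the entropy balance.* We have $\mathbb EK_t=\mathbb E\log\frac{\nu_t(S\setminus T_t)}{\pi_t(S\setminus T_t)}$. When $v$ is revealed, this logarithm changes by $-\log(q_t(v)/p_t(v))$. Between revelations, its derivative has conditional mean $-\sum_v(q_t-p_t)\dot h_t$, because the contribution of $\nu_t$ has conditional mean zero. So for almost every $t$,
$$\frac d{dt}\mathbb EK_t=-\mathbb E\sum_v\Big(w_tq_t\log\frac{q_t}{p_t}+(q_t-p_t)\dot h_t\Big).$$

Let $\varphi(x)=x\log x-x+1$. Since $\sum_v(q_t-p_t)=0$, the sum inside the expectation equals
$$\sum_{\text{active}}w_tp_t\,\varphi\Big(\frac{q_t}{p_t}\Big)+\sum_{\text{active}}(1-w_t)(q_t-p_t)-\mathbf 1[t\le t_1]\sum_{\text{frozen}}(q_t-p_t).$$
For $x\le2$ we have $\varphi(x)\ge(x-1)^2/4$. For $x\ge2$ we have $2\varphi(x)/x\ge\varphi(2)>1/4$. So the first term is at least $G_t/4$. In the second term, $q_t-p_t\ge q_t/2$ whenever $w_t<1$. Integrating and using (8), we get
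$$\mathbb EK_t+\frac14\mathbb E\int_0^tG_s\,ds+\frac12B(t)\le K+\frac1\theta\int_0^{\min\{t,t_1\}}B(s)\,ds .$$

Gronwall's inequality gives $B(s)\le2Ke^{2s/\theta}$ for $s\le t_1$. The right-hand side is therefore at most
$$K':=Ke^{2t_1/\theta}=(12D)^{10D}K .$$
For all $t\le t_*$, we conclude that
$$\mathbb EK_t\le K',\qquad\mathbb E\int_0^{t_*}G_s\,ds\le4K',\qquad\mathbb EN_t\le2K'/\theta. \tag{9}$$

*Step 2: the bound on $W$.* Fix $t\le t_1$ and the state $X_t$, and let $F(R)$ count the frozen elements of $R$. Every frozen element has $h_t=2\theta$. So for $0\le s\le2\theta$, Claim 5.2 applies to the distribution proportional to $\pi_te^{-sF}$.

Let $M(s)$ be the mean of $F$ under this distribution. Then $-M'(s)$ is the variance of $F$, which is at most $\Gamma M(s)$ by (2). Hence $M(s)\ge M(0)e^{-\Gamma s}$. Since $2\theta\Gamma\ge1$,
$$-\log\mathbb E_{\pi_t}e^{-2\theta F}=\int_0^{2\theta}M(s)\,ds\ge\frac{M(0)}{2\Gamma}.$$
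Applying (5) to $-2\theta F$ gives
$$\sum_{\text{frozen}}p_t=M(0)\le2\Gamma\Big(K_t+2\theta\sum_{\text{frozen}}q_t\Big).$$
By (8) and (9), the right-hand side has expectation at most $10\Gamma K'$. With (6), this yields $W\le36K'+10\Gamma t_1K'$.

*Step 3: the unrevealed elements.* Let $V_s=|\{v\in S:E_v>s\}|$. The process $e^sV_s$ is a martingale with mean $k$, variance at most $ke^s$ and no upward jumps. Let $\tau\le\infty$ be the first time it reaches $2k$, and put $Y=2ke^{-\tau}$. Since $V_s$ is nonincreasing,
$$V_s\le2ke^{-s}+Y\qquad\text{for all }s\ge0 .$$
Doob's inequality gives $\Pr[\tau\le s]\le e^s/k$. Thus $\Pr[Y\ge y]\le2/y$ for $y>0$, and $\mathbb E\sqrt Y\le3$.

Suppose that $m_\sigma>0$. Then $\sigma\ge\log4>\theta$ and $ke^{-\sigma}\le m_\sigma/4$. Every unrevealed element of $S$ is frozen or has $E_v>\sigma-\theta$. Therefore
$$m_\sigma\le N_{t_*}+V_{\sigma-\theta}\le N_{t_*}+Y+\tfrac12e^\theta m_\sigma .$$
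Since $e^\theta/2\le2/3$, we have $m_\sigma\le3(N_{t_*}+Y)$, which also holds when $m_\sigma=0$. By (9), $\mathbb E\sqrt{m_\sigma}\le\sqrt{6K'/\theta}+6$. ∎

It remains to deduce the main theorem and its first two corollaries.

*Proof of Theorem 1.2.* For admissible $f$, the two inequalities of Lemma 5.1 give
$$|\mathbb E_\nu f-\mathbb E_\mu f|\le L\sqrt{\mathrm{KL}(\nu\|\mu)+1}. \tag{10}$$
If $\nu$ is $\mu$ conditioned on an event $B$, then $\mathrm{KL}(\nu\|\mu)=\log(1/\mu(B))$. Taking $B=\{f\ge\mathbb Ef+t\}$ or $B=\{f\le\mathbb Ef-t\}$ shows that each of these events has measure at most $e^{1-t^2/L^2}$.

The function $d(\cdot,A)$ is admissible. Indeed, let $\alpha_S$ attain the maximum in its definition, and use $S\setminus U\subseteq(S\setminus S')\cup(S'\setminus U)$ for $U\in A$.

Let $t>0$ and $B=\{d(\cdot,A)\ge t\}$, and assume $\mu(B)>0$. Applying (10) to $\mu$ conditioned on $A$ and on $B$ gives
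$$t^2\le2L^2\left(2+\log\frac1{\mu(A)\mu(B)}\right).$$
Since $A$ and $B$ are disjoint, the logarithm is at least $\log4>1$. Hence $t^2\le6L^2\log\frac1{\mu(A)\mu(B)}$. Both statements follow with $C_D=6L^2$. ∎

*Proof of Corollary 1.3.* For $|T|\le\ell-2$, the links $(\mu_\ell)^T$ and $\mu^T$ have the same local walk. By (1), its second eigenvalue is at most $\eta/(k-\ell)\le D/\ell$. ∎

*Proof of Corollary 1.5.* In case (i), the function $f/\sqrt k$ is admissible with $\alpha_S=\mathbf 1_S/\sqrt k$.

In case (ii), the function $\sqrt f$ is admissible with $\alpha_S=a_S/\sqrt{f(S)}$, taking $\alpha_S=0$ when $f(S)=0$. Theorem 1.2 gives $\operatorname{Var}\sqrt f=O(C_D)$, and so $|\sqrt{\mathbb Ef}-\mathbb E\sqrt f|=O(\sqrt{C_D})$. With probability at least $1-e^{-u}$, we therefore have $|\sqrt f-\sqrt{\mathbb Ef}|\le s$ for some $s=O(\sqrt{C_Du})$. Then $|f-\mathbb Ef|\le2s\sqrt{\mathbb Ef}+s^2$. ∎

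## References

- [AJKPV22] N. Anari, V. Jain, F. Koehler, H. T. Pham, T.-D. Vuong. Entropic independence: optimal mixing of down-up random walks. STOC 2022.
- [AK25] R. Adamczak, I. Kavvadias. Matrix concentration inequalities for dependent binary random variables. arXiv:2504.08138.
- [AKV24] N. Anari, F. Koehler, T.-D. Vuong. Trickle-down in localization schemes and applications. STOC 2024.
- [AL20] V. L. Alev, L. C. Lau. Improved analysis of higher order random walks and applications. STOC 2020.
- [ALG20] N. Anari, K. Liu, S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. FOCS 2020.
- [AP21] R. Adamczak, B. Polaczyk. Concentration inequalities for some negatively dependent binary random variables. arXiv:2108.12636.
- [BH26] A. Basu, M. Hopkins. Counting and concentration on pseudorandom hypergraphs. arXiv:2612.11299.
- [BLM13] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.
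- [BNZ26] M. Bafna, Q. T. Nguyen, T. Zhang. Gap amplification for local Hamiltonians with combinatorial soundness. arXiv:2610.04952.
- [CE22] Y. Chen, R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. FOCS 2022.
- [CFYZ21] X. Chen, W. Feng, Y. Yin, X. Zhang. Rapid mixing of Glauber dynamics via spectral independence for all degrees. FOCS 2021.
- [CGM19] M. Cryan, H. Guo, G. Mousa. Modified log-Sobolev inequalities for strongly log-concave distributions. FOCS 2019.
- [CLV21] Z. Chen, K. Liu, E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. STOC 2021.
- [DH24] Y. Dikstein, M. Hopkins. Chernoff bounds and reverse hypercontractivity on HDX. FOCS 2024; arXiv:2404.10961.
- [DKS08] P. Diaconis, K. Khare, L. Saloff-Coste. Gibbs sampling, exponential families and orthogonal polynomials. *Statist. Sci.* 23, 2008.
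- [E26] E. Ercan. Lorentzian entropy, subgaussian matrix concentration, and sharp functional inequalities for all matroids. arXiv:2611.00626.
- [GLL22] T. Gur, N. Lifshitz, S. Liu. Hypercontractivity on high dimensional expanders. STOC 2022.
- [JPV26] V. Jain, H. T. Pham, T.-D. Vuong. Entropic independence via sparse localization. arXiv:2604.10902.
- [KKS22] T. Kaufman, R. Kyng, F. Soldà. Scalar and matrix Chernoff bounds from $\ell_\infty$-independence. SODA 2022; arXiv:2111.02177.
- [KO18] T. Kaufman, I. Oppenheim. Construction of new local spectral high dimensional expanders. STOC 2018.
- [LSV05] A. Lubotzky, B. Samuels, U. Vishne. Explicit constructions of Ramanujan complexes of type $\tilde A_d$. *European J. Combin.* 26, 2005.
- [M96] K. Marton. A measure concentration inequality for contracting Markov chains. *Geom. Funct. Anal.* 6, 1996.
- [O18] I. Oppenheim. Local spectral expansion approach to high dimensional expanders, Part I. *Discrete Comput. Geom.* 59, 2018.
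- [P14] D. Paulin. The convex distance inequality for dependent random variables, with applications to the stochastic travelling salesman and other problems. *Electron. J. Probab.* 19, 2014.
- [PP14] R. Pemantle, Y. Peres. Concentration of Lipschitz functionals of determinantal and other strong Rayleigh measures. *Combin. Probab. Comput.* 23, 2014.
- [R13] M. Reitzner. Poisson point processes: large deviation inequalities for the convex distance. *Electron. Commun. Probab.* 18, 2013.
- [T95] M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS* 81, 1995.

## A Missing proofs

*Proof of Lemma 4.2.* The hypotheses pass to links, so it suffices to bound the local walk of $z*\pi$ itself. We may assume that $m\ge2$ and $\rho>1$.

For each link, let $Z_T$ be the generating polynomial of $\pi^T$. Put $a_T=\nabla\log Z_T$ and $H_T=\nabla^2\log Z_T$. If $a_T(v)>0$, then $\log Z_{T+v}=\log Z_T+\log a_T(v)+\text{const}$. Differentiating this identity once and twice gives
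$$\partial_va_T=a_T(v)\,(a_{T+v}-a_T),\qquad\partial_vH_T=a_T(v)\,(H_{T+v}-H_T)+\frac{H_Te_ve_v^\top H_T}{a_T(v)}. \tag{11}$$
If $a_T(v)=0$, then $Z_T$ does not depend on the variable $v$, and we ignore that coordinate.

Let $y=(z-1)/(\rho-1)\in[0,1]^n$, and evaluate everything at $1+sy$. Let $\kappa(s)$ be the least $\kappa\ge0$ such that $H_T\preceq\kappa\operatorname{diag}(a_T)$ for all $T$.

At $s=0$, the vector $a_T$ lists the marginals of $\pi^T$, and $H_T$ is its covariance matrix minus $\operatorname{diag}(a_T)$. The covariance matrix annihilates constant vectors, so (1) gives $\kappa(0)\le(m-1)\gamma$.

The function $\kappa$ is the maximum of $0$ and a compact family of smooth quotients $x^\top H_Tx/x^\top\operatorname{diag}(a_T)x$. So it is continuous, and its right derivative is the largest derivative of a function attaining the maximum.

Let $(T,x)$ attain the maximum, normalized by $x^\top\operatorname{diag}(a_T)x=1$. Then $H_Tx=\kappa\operatorname{diag}(a_T)x$. By (11), the derivative of this quotient is
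$$\sum_vy_va_T(v)\,x^\top\big(H_{T+v}-\kappa\operatorname{diag}(a_{T+v})\big)x+\kappa^2\sum_vy_va_T(v)x_v^2\le\kappa^2 .$$
Hence $\kappa(s)\le\kappa(0)/(1-s\kappa(0))$ on $[0,\rho-1]$, and $\kappa(\rho-1)\le2(m-1)\gamma$.

Finally, $z*\pi$ has marginals $p^z(v)=z_va_\emptyset(v)$, and
$$\operatorname{Cov}(z*\pi)-\operatorname{diag}(p^z)=\operatorname{diag}(z)\,H_\emptyset\operatorname{diag}(z)\preceq2\rho(m-1)\gamma\operatorname{diag}(p^z).$$
By (1), its local walk has second eigenvalue at most $2\rho\gamma$. ∎

*Proof of Lemma 4.3.* For $R,R'\in\operatorname{supp}\pi$ that share exactly $m-1$ elements, put
$$\omega(R,R')=\frac{\pi(R)\pi(R')}{\sum_{R''\supseteq R\cap R'}\pi(R'')}.$$
Then $\mathcal E_\pi(f)=\frac12\sum_{R,R'}\omega(R,R')(f(R)-f(R'))^2$. Also, for each $v\in R$,
$$\sum_{R':\,R\setminus R'=\{v\}}\omega(R,R')\le\pi(R). \tag{12}$$

By the Poincaré inequality, this weighted graph is connected. So there is a unique mean-zero function $\psi$ with
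$$\sum_{R'}\omega(R,R')\big(\psi(R)-\psi(R')\big)=\pi(R)\big(c(R)-\langle c,1\rangle_p\big).$$
Set $J(R,R')=\omega(R,R')\big(\psi(R')-\psi(R)\big)_+$. This flow depends continuously on $(\pi,c)$ and satisfies (3).

Multiply the equation for $\psi$ by $\psi(R)$ and sum over $R$. The Poincaré inequality and (2) give
$$\mathcal E_\pi(\psi)=\operatorname{Cov}_\pi(\psi,c(R))\le\sqrt{\Gamma\mathcal E_\pi(\psi)}\cdot\sqrt\Gamma\,\|c\|_p .$$
Hence $\sum_{R,R'}J^2/\omega=\mathcal E_\pi(\psi)\le\Gamma^2\|c\|_p^2$. By Cauchy–Schwarz and (12), each left-hand side in (4) is at most $\sum_{R,R'}J^2/\omega$. ∎

## B Inclusion sampling

We use the reduction to blocks from [DH24], together with a correlation bound of the kind proved in [GLL22].

*Proof of Corollary 1.6.* Let $r=\lfloor k/(2\eta i)\rfloor$. We may assume $r\ge1$ and $\varepsilon\le1$, since otherwise the bound is trivial. Order $S$ uniformly at random and cut its first $ri\le k/2$ elements into blocks $B_1,\dots,B_r$ of size $i$.

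By (1), any two of these $ri$ elements have maximal correlation at most $\beta=2\eta/k$, conditionally on any set of the others.

Suppose that a variable $X$ has maximal correlation at most $b$ with each $Y_j$, conditionally on $Y_1,\dots,Y_{j-1}$. Summing the variances of the martingale increments gives
$$\operatorname{Var}\mathbb E[f(X)\mid Y_1,\dots,Y_i]\le ib^2\operatorname{Var}f(X).$$
Apply this first with $X$ a single element, and then with $X$ a block. It follows that two blocks have maximal correlation at most $i\beta\le1/r$, conditionally on any set of other blocks.

So the law of $\{B_1,\dots,B_r\}$ is an $r$-homogeneous $(1/r)$-local spectral expander on the ground set $\binom{[n]}i$. Let $\bar U=\frac1r\sum_j\phi(B_j)$. The function $\sqrt r\,\bar U$ is admissible, so Theorem 1.2 with $D=1$ gives
$$\mathbb E\exp\big(c_0r(\bar U-\mathbb E\bar U)^2\big)\le2$$
for an absolute constant $c_0>0$. Since $U=\mathbb E[\bar U\mid S]$, Jensen's inequality gives the same bound for $U$. Markov's inequality completes the proof. ∎

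## C Spectral independence does not imply concentration of the whole sample

We use one fact from [DKS08]. If $x\sim\mathrm{Beta}(a,b)$, then the squared maximal correlation between $x$ and $N$ coin flips of bias $x$ is $N/(N+a+b)$. This is the second eigenvalue of the beta-binomial Gibbs sampler.

Fix an integer $M\ge4$ and let $k$ be a power of two. Draw $x\sim\mathrm{Beta}(k,k)$. Given $x$, do the following independently for each dyadic interval $I\subseteq[k]$.

1. If $|I|=2^j$, draw a string $c_I$ of $M^j$ coin flips of bias $x$.
2. Give each site $i\in I$ a string $s_{I,i}$, uniformly at random subject to $\bigoplus_{i\in I}s_{I,i}=c_I$.

Let $\xi_i=(s_{I,i})_{I\ni i}$, and let $\mu$ be the law of the $k$-element set $\{(i,\xi_i):i\in[k]\}$.

**Claim C.1.** *The distribution $\mu$ is $(2M+2)$-spectrally independent.*

*Proof.* A link fixes $\xi_i$ at some sites. Call the other sites *free*. Let $N$ be the total number of flips in intervals with no free site. In the link, $x$ has a beta distribution whose parameters sum to $2k+N$. Given $x$, different intervals remain independent.

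For a free site $i$, let $N_i$ be the total number of flips in intervals whose only free site is $i$. The variable $\xi_i$ encodes these flips together with independent uniform noise. Its squared maximal correlation with $x$ is therefore $\rho_i^2\le N_i/(2k+N)$.

Let $I_i$ be the largest interval whose only free site is $i$, and write $|I_i|=2^j$. If $j=0$, then $N_i=1$. Otherwise $N_i\le2M^j$, while the half of $I_i$ that avoids $i$ contributes $M^{j-1}$ flips to $N$. The intervals $I_i$ are disjoint. Hence $\sum_iN_i\le k+2MN$, and $\sum_i\rho_i^2\le2M$.

Call two free sites *partners* if they are the only free sites of some interval. Each free site has at most one partner. Two free sites that are not partners are independent given $x$, because every interval containing both has a third free site.

For any functions $f_i$, the law of total variance now gives
$$\operatorname{Var}\sum_if_i(\xi_i)\le2\sum_i\operatorname{Var}f_i+\Big(\sum_i\rho_i\sqrt{\operatorname{Var}f_i}\Big)^2\le(2+2M)\sum_i\mathbb Ef_i^2,$$
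where the sums run over the free sites. ∎

*Proof of Proposition 1.4.* Let $j=\lceil2\log_Mk\rceil\le\log_2k$. There are $k/2^j\ge\frac12k^{1-2/\log_2M}$ intervals of length $2^j$, and each carries at least $k^2$ flips. Let $A$ be the event that all of them have a strict majority of heads, and let $B$ be the same event for tails. Both events are determined by the sample.

With probability $1-o(1)$, we have $|x-1/2|\ge k^{-2/3}$. By Hoeffding's inequality, a union bound and symmetry, $\mu(A)=\mu(B)=1/2-o(1)$.

A set in $A$ and a set in $B$ differ at some site of every interval of length $2^j$. Choosing $M$ with $2/\log_2M<\varepsilon$ and applying Claim C.1 completes the proof. ∎
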